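# Global classical solutions for a two-dimensional viscous heat-conducting gas with large initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the compressible Navier–Stokes–Fourier system on the two-dimensional torus, with constant shear viscosity, bulk viscosity $\lambda=\rho^\beta$ and heat conductivity $\kappa=\kappa_1+\kappa_2\theta^b$. For barotropic flow with these viscosities, Vaigant and Kazhikhov obtained global smooth solutions with large data when $\beta>3$, and Huang and Li reached $\beta>4/3$.

We prove the corresponding theorem for a heat-conducting gas. If $\beta>4/3$, then all smooth data with positive density and temperature generate a unique global classical solution. This holds for the ideal polytropic gas for every $b>0$, and for the radiative gas for every $b>3$. No smallness or symmetry is assumed. The main step is a joint estimate of the acceleration and the heat flux, whose only logarithmic loss has a coefficient independent of the maximum of the density.

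## 1. Introduction

The motion of a viscous heat-conducting gas on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ is governed by

$$
\begin{aligned}
\rho_t+\operatorname{div}(\rho u)&=0,\\
\rho\dot u+\nabla P&=\mu\Delta u+\nabla\big((\mu+\lambda)\operatorname{div}u\big),\\
\rho e_\theta\dot\theta+\theta P_\theta\operatorname{div}u&=\operatorname{div}(\kappa\nabla\theta)+Q.
\end{aligned}\tag{1.1}
$$

The unknowns are the density $\rho$, the velocity $u=(u_1,u_2)$ and the absolute temperature $\theta$. We write $\dot f=D_tf=f_t+u\cdot\nabla f$ for the material derivative. The viscous heating is

$$Q=2\mu|\mathbb Du|^2+\lambda(\operatorname{div}u)^2,\qquad \mathbb Du=\tfrac12(\nabla u+\nabla u^{T}).$$

The pressure and the specific internal energy are

$$P=R\rho\theta+\frac a3\theta^4,\qquad e=C_v\theta+\frac{a\theta^4}{\rho},\tag{1.2}$$

where $R,C_v>0$ and $a\ge0$. The case $a=0$ is the ideal polytropic gas, and $a>0$ is the radiative gas. The transport coefficients are

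$$\mu=\text{const}>0,\qquad \lambda=\rho^\beta,\qquad \kappa=\kappa_1+\kappa_2\theta^b,\tag{1.3}$$

with $\kappa_1,\kappa_2>0$. We prescribe

$$(\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0).\tag{1.4}$$

A basic question is whether smooth solutions with large data exist for all time. We recall the results closest to ours.

- In one dimension, Kazhikhov and Shelukhin [18] gave a positive answer for the ideal gas. Kawohl [17] treated real gases whose conductivity grows with the temperature. For the radiative and reactive gas, Liao and Zhao [19] solved the Cauchy problem, and Gong, He and Liao [9] proved the stability of weak rarefaction waves under large perturbations. One-dimensional methods also apply to symmetric flows away from the origin [14].

- In several dimensions, global classical solutions are known near equilibrium [20] and for small energy [12]. For large data there are weak solutions under various constitutive assumptions [2, 7, 8], and there are conditional regularity criteria, such as [24] in two dimensions.

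- For two-dimensional *barotropic* flow with $\mu$ constant and $\lambda=\rho^\beta$, Vaigant and Kazhikhov [22] proved global regularity for large data when $\beta>3$. Perepelitsa [21] studied the large-time behavior, and Jiu, Wang and Xin [15] allowed vacuum. Huang and Li [11] lowered the threshold to $\beta>4/3$, and Fan, Li and Li [6] treated bounded domains.

As far as we know, it has remained open whether the Vaigant–Kazhikhov theorem holds for a heat-conducting gas, for any value of $\beta$. We show that it does, in the whole range of [11].

**Theorem 1.1.** *Let $a=0$. Suppose that*

- *the exponents satisfy $\beta>4/3$ and $b>0$;*
- *$(\rho_0,u_0,\theta_0)\in H^s(\mathbb T^2)$ for an integer $s\ge3$, with $\min\rho_0>0$ and $\min\theta_0>0$.*

*Then (1.1)–(1.4) has a unique global solution such that, for every $T<\infty$,*

$$
\begin{gathered}
(\rho,u,\theta)\in C([0,T];H^s),\qquad (u,\theta)\in L^2(0,T;H^{s+1}),\\
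\min_{[0,T]\times\mathbb T^2}\rho>0,\qquad \min_{[0,T]\times\mathbb T^2}\theta>0.
\end{gathered}\tag{1.5}
$$

*In particular, $C^\infty$ data give a solution in $C^\infty([0,\infty)\times\mathbb T^2)$.*

**Remark 1.1.**

- There is no restriction on the size of the data or on the positive constants $\mu,R,C_v,\kappa_1,\kappa_2$. Every adiabatic exponent $\gamma=1+R/C_v>1$ is allowed.
- The range $b>0$ contains the hard-sphere growth rate $b=1/2$ and the radiative rate $b=3$.
- We do not treat constant conductivity or constant bulk viscosity, and our bounds are not uniform as $T\to\infty$.

The same proof covers the equation of state considered in [9, 19].

**Theorem 1.2.** *Let $a>0$ be arbitrary. For the same data, the conclusions of Theorem 1.1 hold if $\beta>4/3$ and $b>3$.*

We now describe the difficulty. Put $\nu=2\mu+\lambda$, let $F=\nu\operatorname{div}u-P$ be the effective viscous flux, and let $M$ bound the density. The barotropic proof estimates $\int F^2/\nu$ and obtains $\log(3+\|\nabla u\|_{L^2})\lesssim M^{1+\varepsilon}$. A transport equation for $\rho^\beta$ then bounds $M$.

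With heat conduction, the first estimate contains the new term $\int FP_\theta\dot\theta/\nu$. Inserting the temperature equation and integrating by parts produces $\nabla\rho$, which is not yet controlled. On the other hand, an estimate of $\dot\theta$ itself involves the time derivative of $Q$, and hence one more derivative of the velocity.

Our starting point is the one-dimensional scheme of Gong, He and Liao [9], which builds on [17, 18, 19]. It has three parts:

1. A dissipation functional is bounded in $L^1_t$, independently of the a priori pointwise bounds. The growth of $\kappa$ turns this into control of the temperature.
2. The density is bounded through a representation along particle paths.
3. The energy equation is tested with the time derivative of the Kirchhoff transform of $\theta$, and the time-differentiated momentum equation with the acceleration. The resulting auxiliary functions are estimated together.

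In two dimensions we carry out the third part before the second, and track the dependence on $M$. Three observations make this possible.

- The usual estimate of $\dot u$ contains $\int\lambda|\nabla u|^4$, which costs a factor $M^\beta$. This loss comes only from $\int\dot F\det\nabla u$. Up to a time derivative, that term is a sum of Jacobian integrals, which cost only a factor $M$.
- The failure of $H^1\subset L^\infty$ produces a logarithm in the Gronwall inequality. Its coefficient is bounded in $L^1_t$ *independently of $M$*. We therefore obtain a single exponential of $M^{1+\varepsilon}$, rather than a double exponential.
- The square root of our main functional has a time integral that is polynomial in $M$. This replaces the barotropic first-order estimate in the bound for the density.

Several other ingredients are borrowed. The use of $\dot u$ goes back to Hoff [10], and moving a time derivative onto the viscous heating is a device used, for example, in [12]. Section 4 follows the outline of [22, 21, 11]. Jacobian estimates were used at first order in [5, 21, 11]. Lemma 2.5 and the interpolation (3.8) are adapted from [11].

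Section 2 contains the basic estimates. The auxiliary functions are estimated in Section 3. Sections 4 and 5 give pointwise bounds for the density and the temperature. The theorems are proved in Section 6.

**Notations.** Integrals without a domain are over $\mathbb T^2$, and $\bar f=\int f$. We write $\|\cdot\|_q$ for the $L^q(\mathbb T^2)$ norm and $\|\cdot\|=\|\cdot\|_2$. We set

$$\nabla^\perp=(-\partial_2,\partial_1),\qquad \operatorname{curl}u=\partial_1u_2-\partial_2u_1,\qquad \{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g.$$

Constants $C$ may depend on the data, the parameters of the system and the time $T^*$ introduced below. **They never depend on $T$ or $M$.** We write $A\lesssim A'$ for $A\le CA'$, and $A\sim A'$ if also $A'\lesssim A$.

## 2. Preliminaries

We prove both theorems at once. Throughout, $\beta>4/3$, and either $a=0$, $b>0$, or $a>0$, $b>3$.

Since $P_\rho>0$ and $e_\theta>0$, the classical local theory of symmetric hyperbolic–parabolic systems applies [23, 16].

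**Lemma 2.1 (Local existence).** *For data as in Theorem 1.1, there is a unique solution in the class (1.5) on some interval $[0,T_0]$. The time $T_0>0$ depends only on an upper bound for the $H^s$ norm of the data and on positive lower bounds for $\rho_0$ and $\theta_0$.*

Such solutions satisfy $\dot u,\dot\theta\in L^2_tH^2\cap H^1_tL^2$, which justifies the computations below. We also use the following known inequalities.

**Lemma 2.2.** *On $\mathbb T^2$, for $2\le q<\infty$,*

$$\|f\|_q\le C\sqrt q\,\|f\|_{H^1},\qquad \|f\|_q\le C_q\|f\|^{2/q}\|f\|_{H^1}^{1-2/q},\tag{2.1}$$

$$\|f\|_\infty^2\le C(1+\|f\|_{H^1}^2)\log(3+\|f\|_{H^2}),\tag{2.2}$$

$$\Big|\int f\{g,h\}\Big|\le C\|\nabla f\|\,\|\nabla g\|\,\|\nabla h\|.\tag{2.3}$$

*For vector fields, $\|\nabla u\|_q\le C_q(\|\operatorname{div}u\|_q+\|\operatorname{curl}u\|_q)$ and*

$$\|\nabla u\|_\infty\le C(\|\operatorname{div}u\|_\infty+\|\operatorname{curl}u\|_\infty)\log(3+\|\nabla^2u\|_4)+C(1+\|\nabla u\|).\tag{2.4}$$

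*If $\Sigma\subset\mathbb T^2$ has measure at least $\sigma>0$, then*

$$\|f\|_{H^1}\le C_\sigma\big(\|\nabla f\|+\|f\|_{L^2(\Sigma)}\big).\tag{2.5}$$

Here (2.2) is the Brezis–Gallouet inequality [3]. Inequality (2.3) is Wente's inequality, which also follows from [4] and $H^1\subset BMO$. For (2.4), see [1, 13].

Let $T^*$ be the maximal existence time, and suppose for contradiction that $T^*<\infty$. Fix $T<T^*$ and set

$$M=3+\max_{[0,T]\times\mathbb T^2}\rho.$$

All estimates below are on $[0,T]$. Since $\beta>4/3$, we can fix $\varepsilon\in(0,1]$ such that

$$1+\frac\beta4+\varepsilon<\beta.\tag{2.6}$$

Define

$$
\begin{gathered}
\xi=\operatorname{div}u,\qquad \omega=\operatorname{curl}u,\qquad J=\{u_1,u_2\},\\
\nu=2\mu+\lambda,\qquad F=\nu\xi-P,\\
c=\rho e_\theta=C_v\rho+4a\theta^3,\qquad K=\kappa_1\theta+\frac{\kappa_2\theta^{1+b}}{1+b}.
\end{gathered}
$$

The last two equations of (1.1) become

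$$\rho\dot u=\nabla F+\mu\nabla^\perp\omega,\qquad c\dot\theta=\Delta K+Q-\theta P_\theta\xi.\tag{2.7}$$

Moreover,

$$Q=\nu\xi^2+\mu\omega^2-4\mu J,\qquad Q\ge\tfrac12\nu\xi^2,\qquad P\sim\theta P_\theta\sim\theta c\sim\rho e.\tag{2.8}$$

We introduce

$$D(t)=\int Q=\int(\nu\xi^2+\mu\omega^2),\qquad V(t)=1+D(t)+\int\frac{P^2}{\nu}.$$

Then $\|\nabla u\|^2\lesssim D$ and $\int F^2/\nu\le2V$. We will often use the identities $\frac d{dt}\int f=\int(\dot f+\xi f)$ and $\frac d{dt}\int\rho f=\int\rho\dot f$.

**Lemma 2.3 (Basic energy estimates).** *For each fixed $\phi\in C^1([0,\infty))$,*

$$\int(\rho|u|^2+P)\lesssim1,\qquad \|u\|_{H^1}^2\lesssim1+D,\qquad \|\phi(\theta)\|_{H^1}\le C_\phi\big(1+\|\nabla\phi(\theta)\|\big).$$

*Proof.* The mass $\bar\rho$ and the energy $\int\rho(e+|u|^2/2)$ are conserved. This gives the first bound. The entropy identity reads

$$\frac d{dt}\int\Big(C_v\rho\log\theta-R\rho\log\rho+\frac43a\theta^3\Big)=\int\Big(\frac Q\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big)\ge0.$$

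Together with the energy bound, it gives $\int\rho\log\rho\le C$. Hence $\int_{\{\rho>l\}}\rho\le\bar\rho/4$ for some $l$ depending only on the data and the parameters. It follows that $\{\rho\ge\bar\rho/2\}$ has measure at least $\bar\rho/(4l)$.

The integral of $\theta+|u|^2$ over this set is bounded. By Chebyshev's inequality, $\theta+|u|^2\le C$ on a set of measure at least $\bar\rho/(8l)$. Now apply (2.5). ∎

Next we test the temperature equation with functions of $\theta$, as in [7]. Let $f\ge0$ be Lipschitz on $[0,\infty)$, with $z^3f(z)$ nondecreasing, and put

$$f_1(\theta)=\int_0^\theta f(z)\,dz,\qquad f_4(\theta)=\int_0^\theta4z^3f(z)\,dz.$$

Then $0\le af_4(\theta)\lesssim Pf(\theta)$, and

$$\int c\dot\theta f(\theta)=\frac d{dt}\int(C_v\rho f_1+af_4)-a\int f_4\xi.$$

Thus (2.7) gives, with $C$ independent of $f$,

$$\Big|\frac d{dt}\int(C_v\rho f_1+af_4)+\int\kappa f'(\theta)|\nabla\theta|^2-\int Qf(\theta)\Big|\le C\int P|\xi|f(\theta).\tag{2.9}$$

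The growth of $\kappa$ now yields a bound for the unweighted dissipation.

**Lemma 2.4.** *We have $\int_0^TV\,dt\lesssim1$ and $|\bar F|\lesssim V^{1/2}$.*

*Proof.* Let $n=1$ if $a=0$, and $n=4$ if $a>0$. In both cases $n<1+b$. Choose $\tau\in(0,1/3]$ so small that

$$\vartheta:=\frac{n(1+\tau)}{1+b-\tau}<1,$$

and put $g=(1+\theta)^{(1+b-\tau)/2}$. Since $\rho^{1+\tau}\lesssim\nu$,

$$\frac{P^2}\nu\lesssim(\rho\theta)^{1-\tau}\theta^{1+\tau}+a^2\theta^8\lesssim P^{1-\tau}g^{2\vartheta}.\tag{2.10}$$

Hölder's inequality, Lemma 2.3 and (2.1) give

$$\int\frac{P^2}\nu\lesssim\|g^{2\vartheta}\|_{1/\tau}\lesssim\|g\|_{H^1}^{2\vartheta}.$$

Take $f=(1+\theta)^{-\tau}$ in (2.9). For this choice,

$$0\le C_v\rho f_1+af_4\le\rho e,\qquad -\kappa f'|\nabla\theta|^2\sim|\nabla g|^2.$$

Also $Q-CP|\xi|\ge-C'P^2/\nu$ by (2.8). Integrating in time and using Lemma 2.3, we get

$$\int_0^T\|g\|_{H^1}^2dt\lesssim1+\int_0^T\!\!\int\frac{P^2}\nu\,dt\lesssim1+\int_0^T\|g\|_{H^1}^{2\vartheta}dt.$$

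Since $\vartheta<1$, it follows that

$$\int_0^T\Big(\|g\|_{H^1}^2+\int\frac{P^2}\nu\Big)dt\lesssim1.\tag{2.11}$$

The first claim now follows from the kinetic energy balance

$$\frac12\frac d{dt}\int\rho|u|^2+D=\int P\xi\le\frac D2+\frac12\int\frac{P^2}\nu.$$

Finally, $\frac d{dt}\int\lambda=(1-\beta)\int\lambda\xi$ and $|\int\lambda\xi|\le(\int\lambda)^{1/2}D^{1/2}$. Hence $\int\lambda\lesssim1$, and $\bar F=\int\lambda\xi-\int P$ satisfies the second claim. ∎

**Lemma 2.5.** *For $3\le q<\infty$,*

$$\|\rho u\|_q\le C_qM^{1+\beta/4}V^{1/2-1/q}.\tag{2.12}$$

*Proof.* Let $\alpha=\alpha_0M^{-\beta/2}$. We choose $0<\alpha_0\le\min\{1,2(1-\vartheta)\}$, independent of $M$, so small that $\alpha^2\nu\le\mu/2$. Testing the momentum equation with $|u|^\alpha u$ gives

$$
\begin{aligned}
&\frac1{2+\alpha}\frac d{dt}\int\rho|u|^{2+\alpha}+\int|u|^\alpha\Big(\mu|\nabla u|^2+\frac\nu2\xi^2\Big)\\
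&\qquad\le\int|u|^\alpha\big(\alpha\nu|\xi||\nabla u|+P|\xi|+\alpha P|\nabla u|\big).
\end{aligned}
$$

The three terms in the last bracket are at most

$$\frac\nu4\xi^2+\frac\mu2|\nabla u|^2,\qquad \frac\nu4\xi^2+\frac{P^2}\nu,\qquad \frac\mu2|\nabla u|^2+\frac{P^2}{4\nu},$$

respectively. By (2.10), therefore,

$$\frac d{dt}\int\rho|u|^{2+\alpha}\lesssim\big\|g^{2\vartheta}(1+|u|)^{\alpha_0}\big\|_{1/\tau}\lesssim\|g\|_{H^1}^{2\vartheta}V^{1-\vartheta}\le\|g\|_{H^1}^2+V.$$

By (2.11) and Lemma 2.4, $\int\rho|u|^{2+\alpha}\lesssim1$. Hence $\|\rho u\|_{2+\alpha}\lesssim M$.

Put $m=(q-2)(2+\alpha)/\alpha$, so that $q\le m\le C_qM^{\beta/2}$. Interpolation and (2.1) give

$$\|\rho u\|_q\le\|\rho u\|_{2+\alpha}^{2/q}\|\rho u\|_m^{1-2/q}\lesssim M\big(\sqrt m\,V^{1/2}\big)^{1-2/q}.$$

This proves (2.12). ∎

## 3. Estimates on the auxiliary functions

Let $k=2+2/b$ and $B=\|\sqrt\rho\,\dot u\|$. We define

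$$
\begin{aligned}
X(t)&=\int c\kappa\dot\theta^2,&\qquad Y(t)&=M^k+B^2+\|\nabla K\|^2+D^2,\\
Z(t)&=\int(\nu\dot\xi^2+\mu\dot\omega^2),&\qquad N(t)&=\int(\nu^2\xi^4+|\nabla u|^4),
\end{aligned}
$$

and

$$W=X+Z+N,\qquad \Xi=N+\big(\|K\|_\infty^2+\|P\|_\infty^2\big)V.$$

Note that $Y\ge M^2$ and $\log Y\ge2$. By Lemma 2.3, $\|K\|_{H^1}^2\lesssim Y$.

The constitutive laws give

$$
\begin{gathered}
K\sim\theta\kappa,\qquad c\lesssim(1+\rho)\kappa,\qquad 1+\rho\lesssim\min\{\nu,M\},\\
P\lesssim MK,\qquad P\lesssim K+M^{k/2}.
\end{gathered}\tag{3.1}
$$

The last bound uses $M\theta\le\theta^{1+b}+M^{1+1/b}$. From (2.7) and (3.1),

$$\|\nabla F\|^2+\mu^2\|\nabla\omega\|^2=\|\rho\dot u\|^2\le MB^2,\qquad \|\Delta K\|^2\lesssim MX+N+\|P\xi\|^2.\tag{3.2}$$

Direct differentiation gives

$$\operatorname{div}\dot u=\dot\xi+\xi^2-2J,\qquad \operatorname{curl}\dot u=\dot\omega+\xi\omega,\qquad\text{so that}\quad\|\nabla\dot u\|^2\lesssim Z+N.\tag{3.3}$$

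We first bound the error terms. The important feature of (3.6) below is that $\log Y$ is not multiplied by a power of $M$.

**Lemma 3.1.** *We have*

$$\|F\|_{H^1}^2\lesssim MB^2+V,\qquad V\lesssim Y^2,\qquad \|K\|_{H^2}^2\lesssim Y^5(1+X).\tag{3.4}$$

*For each of the functions $f=Q$, $f=P^2/\nu$ and $f=P$,*

$$\int fK\lesssim(1+\|f\|_1)(Y\log Y)^{1/2}.\tag{3.5}$$

*For every $\delta>0$,*

$$\Xi\le\delta X+C_\delta\big(M^{1+\varepsilon}+\log Y\big)VY.\tag{3.6}$$

*Proof.* The set $\{\rho\le2\bar\rho\}$ has measure at least $1/2$, and $\nu\lesssim1$ on it. So (2.5) and (3.2) give the first bound in (3.4).

By the div–curl estimate, (2.1) and $\nu\xi=F+P$,

$$N\lesssim\int\frac{F^4}{\nu^2}+\int\frac{P^4}{\nu^2}+\|\omega\|^2\|\nabla\omega\|^2.\tag{3.7}$$

Let $\eta=\varepsilon/\beta\in(0,1)$. We use $\nu\ge2\mu$, Hölder's inequality, (2.1) and $\|F\|^2\lesssim M^\beta V$ to obtain

$$
\begin{aligned}
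\int\frac{F^4}{\nu^2}&\lesssim\Big(\int\frac{F^2}\nu\Big)^{1-\eta}\|F\|_{(2+2\eta)/\eta}^{2+2\eta}\\
&\lesssim V^{1-\eta}\|F\|^{2\eta}\|F\|_{H^1}^2\lesssim M^\varepsilon V\|F\|_{H^1}^2.
\end{aligned}\tag{3.8}
$$

Consequently,

$$N\lesssim M^{1+\varepsilon}VB^2+M^\varepsilon V^2+\int\frac{P^4}{\nu^2}.\tag{3.9}$$

Since $\|P\|_4\lesssim M\|K\|_{H^1}\lesssim Y$, we find $V\lesssim Y^2$ and then $N\lesssim Y^5$. Also $\|P\xi\|^2\lesssim\|P\|_4^4+N$. Together with (3.2), this proves (3.4).

Each $f$ in (3.5) therefore satisfies $\|f\|\lesssim Y^{5/2}$. Take $q=\log Y$. Then $\|f\|^{2/q}\lesssim1$, and

$$\int fK\le\|f\|_1^{1-2/q}\|f\|^{2/q}\|K\|_q\lesssim(1+\|f\|_1)\sqrt q\,Y^{1/2}.$$

This is (3.5).

For (3.6), note that $\int P^4/\nu^2\lesssim\|P\|_\infty^2V$. Since $\int P\lesssim1$, we also have $V\lesssim1+D+\|P\|_\infty$, and thus $M^\varepsilon V\lesssim M^\varepsilon Y+\|P\|_\infty^2$. By (3.1), $\|P\|_\infty^2\lesssim\|K\|_\infty^2+Y$. Hence (3.9), (2.2) and (3.4) give

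$$\Xi\lesssim M^{1+\varepsilon}VY+\|K\|_\infty^2V\lesssim\big(M^{1+\varepsilon}+\log Y+\log(1+X)\big)VY.$$

For $A>0$ we have $1+X\le(1+A/\delta)(1+\delta X/A)$, and so

$$A\log(1+X)\le\delta X+A\log(1+A/\delta).$$

Taking $A=CVY\lesssim Y^3$ proves (3.6). ∎

The next lemma estimates the acceleration without losing a factor $M^\beta$.

**Lemma 3.2.** *There is a constant $C_1$ such that*

$$\frac d{dt}\Big(\frac12B^2-2\int FJ\Big)+\frac12Z\le C_1X+C(\Xi+MVY).\tag{3.10}$$

*Proof.* We use the identities

$$
\begin{gathered}
(D_t+\xi)\partial_1f=\partial_1\dot f+\{f,u_2\},\qquad (D_t+\xi)\partial_2f=\partial_2\dot f-\{f,u_1\},\\
(D_t+\xi)J=\{\dot u_1,u_2\}+\{u_1,\dot u_2\}.
\end{gathered}\tag{3.11}
$$

Apply $D_t+\xi$ to the first equation in (2.7). Its left side becomes $\rho D_t\dot u$. Testing with $\dot u$ and using (3.3), we obtain

$$\frac12\frac d{dt}B^2=I_1+I_2+I_3,$$

where

$$
\begin{aligned}
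I_1&=-\int\dot F(\dot\xi+\xi^2)-\mu\int\dot\omega(\dot\omega+\xi\omega),\\
I_2&=2\int\dot FJ,\\
I_3&=\int\Big(\dot u_1\{F,u_2\}-\dot u_2\{F,u_1\}+\mu\dot u_1\{\omega,u_1\}+\mu\dot u_2\{\omega,u_2\}\Big).
\end{aligned}
$$

By the continuity equation,

$$\dot F=\nu\dot\xi+\mathcal R,\qquad \mathcal R=-\beta\lambda\xi^2+R\rho\theta\xi-P_\theta\dot\theta.$$

By (2.8) and (3.1), $P_\theta^2/\nu\lesssim c^2/\nu\lesssim c\kappa$. Hence $\int\mathcal R^2/\nu\lesssim X+\Xi$, and Young's inequality gives

$$I_1\le-\frac34Z+C\int\Big(\frac{\mathcal R^2}\nu+\nu\xi^4+\xi^2\omega^2\Big)\le-\frac34Z+C_1X+C\Xi.$$

In $I_2$ we move the derivative onto $J$. By (3.11),

$$I_2=2\frac d{dt}\int FJ-2\int F\big(\{\dot u_1,u_2\}+\{u_1,\dot u_2\}\big).$$

By (2.3), (3.2) and (3.3), the last term and $I_3$ are together bounded by

$$C\big(\|\nabla F\|+\|\nabla\omega\|\big)\|\nabla u\|\,\|\nabla\dot u\|\le C(MB^2V)^{1/2}(Z+N)^{1/2}\le\frac14(Z+N)+CMVY.$$

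Adding these estimates proves (3.10). ∎

We turn to the heat flux.

**Lemma 3.3.** *For every $\delta\in(0,1)$,*

$$\frac d{dt}\Big(\frac12\|\nabla K\|^2-\int QK\Big)+\frac12X\le\delta Z+C_\delta(\Xi+MVY).\tag{3.12}$$

*Moreover,*

$$|D'|\le\|\dot Q+\xi Q\|_1\lesssim D^{1/2}(Z+N)^{1/2}.\tag{3.13}$$

*Proof.* By (2.8) and (3.11),

$$\dot Q+\xi Q=2\nu\xi\dot\xi+(\nu-\beta\lambda)\xi^3+2\mu\omega\dot\omega+\mu\xi\omega^2-4\mu\big(\{\dot u_1,u_2\}+\{u_1,\dot u_2\}\big).$$

So (3.13) follows from the Cauchy–Schwarz inequality and (3.3).

Test the second equation in (2.7) with $\dot K=\kappa\dot\theta$. Since $\int Q\dot K=\frac d{dt}\int QK-\int K(\dot Q+\xi Q)$, we get

$$\frac d{dt}\Big(\frac12\|\nabla K\|^2-\int QK\Big)+X=I_4+I_5+I_6,$$

where

$$
\begin{aligned}
I_4&=\int\Big(\frac12\xi|\nabla K|^2-\partial_iu_j\,\partial_iK\,\partial_jK\Big),\\
I_5&=-\int\theta P_\theta\,\xi\,\kappa\dot\theta,\\
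I_6&=-\int K(\dot Q+\xi Q).
\end{aligned}
$$

By (2.1) and (3.2),

$$|I_4|\le C\|\nabla u\|\,\|\nabla K\|\,\|\Delta K\|\le C(VY)^{1/2}(MX+\Xi)^{1/2}\le\frac14X+C(\Xi+MVY).$$

By (3.1), $\theta^2c\kappa\lesssim\nu\theta^2\kappa^2\lesssim\nu K^2$. Therefore

$$|I_5|\le\frac14X+C\int\theta^2c\kappa\,\xi^2\le\frac14X+C\|K\|_\infty^2D.$$

Finally, (3.13) gives $|I_6|\le\delta(Z+N)+C_\delta\|K\|_\infty^2D$. These three bounds prove (3.12). ∎

We now close the two estimates together.

**Lemma 3.4.** *We have*

$$\max_{[0,T]}\log Y\lesssim M^{1+\varepsilon},\qquad \int_0^T\frac WY\,dt\lesssim M^4.\tag{3.14}$$

*Proof.* Let $I\subset[0,T]$ be a closed interval, and let $L$ be a number with $L\ge\max_I\log Y$. Put $C_*=2(C_1+1)$ and $\Lambda=C_2(M+L)$, where $C_2$ is chosen below. On $I$, define

$$\mathcal E=M^k+\frac12B^2-2\int FJ+C_*\Big(\frac12\|\nabla K\|^2-\int QK\Big)+\Lambda(1+D^2).$$

By (2.3), (3.2) and (3.5),

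$$
\begin{aligned}
2\Big|\int FJ\Big|+C_*\int QK&\le CM^{1/2}BD+C(1+D)(LY)^{1/2}\\
&\le\frac14Y+C(M+L)(1+D^2).
\end{aligned}
$$

We can thus fix $C_2$, independently of $I$, $L$ and $M$, so that

$$Y+\Lambda D^2\lesssim\mathcal E\lesssim\Lambda Y.\tag{3.15}$$

By (3.13),

$$(\Lambda D^2)'\le\frac18(Z+N)+C\Lambda^2D^3\le\frac18(Z+N)+C\Lambda V\mathcal E.$$

Add this inequality, (3.10), and $C_*$ times (3.12) with $\delta=1/(8C_*)$. Since $N\le\Xi$, we obtain

$$\mathcal E'+X+\frac14Z+N\le C\Xi+C(M+L)V\mathcal E.$$

Now apply (3.6) with a sufficiently small fixed $\delta$. This yields

$$\mathcal E'+\frac14W\le C_3\big(M^{1+\varepsilon}+L\big)V\mathcal E\quad\text{on }I,\tag{3.16}$$

where $C_3$ is independent of $I$, $L$ and $M$.

By Lemma 2.4, we can divide $[0,T]$ into intervals $[t_j,t_{j+1}]$ on each of which $C_3\int V\,dt\le1/2$. *The number of these intervals is bounded independently of $M$ and $T$.* On the $j$-th interval take

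$$L=L_j:=\max_{[t_j,t_{j+1}]}\log Y.$$

Dividing (3.16) by $\mathcal E$, integrating and using (3.15), we get

$$L_j\le C+\log(M+L_j)+\log Y(t_j)+\frac12\big(M^{1+\varepsilon}+L_j\big).$$

Since $\log(M+L_j)\le M+L_j/4+C$, it follows that

$$L_j\le4\log Y(t_j)+CM^{1+\varepsilon}.$$

We have $Y(0)\le M^k+C$, and $\log Y(t_j)\le L_{j-1}$ for $j\ge1$. A bounded number of iterations proves the first claim.

We may now use (3.16) on $I=[0,T]$ with $L=CM^{1+\varepsilon}$. It gives $\int_0^TW/\mathcal E\,dt\lesssim M^{1+\varepsilon}$. Since $\mathcal E\lesssim M^{1+\varepsilon}Y$ and $\varepsilon\le1$, the second claim follows. ∎

The pointwise bound for $Y$ is exponential in $M$. After integration in time, a polynomial bound holds for $Y^{1/2}$.

**Lemma 3.5.** *Let $S=V+Y^{1/2}+W/Y$ and $k_1=k+\beta+4$. Then*

$$\int_0^TS\,dt\lesssim M^{k_1},\qquad \|\nabla u\|_4\le S^{3/4}.\tag{3.17}$$

*Proof.* Testing the first equation in (2.7) with $\dot u$ gives

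$$B^2=-\int(F\operatorname{div}\dot u+\mu\omega\operatorname{curl}\dot u)\lesssim M^{\beta/2}(VW)^{1/2}.$$

Next, test the second equation with $K$. We have $P|\xi|\lesssim Q+P^2/\nu$ and $cK^2/\kappa\lesssim PK$. Using (3.5) and $\log Y\lesssim M^2$, we find

$$
\begin{aligned}
\|\nabla K\|^2&\lesssim\int\Big(Q+\frac{P^2}\nu\Big)K+X^{1/2}\Big(\int PK\Big)^{1/2}\\
&\lesssim MVY^{1/2}+M^{1/2}W^{1/2}Y^{1/4}.
\end{aligned}
$$

Insert both bounds into the definition of $Y$ and divide by $Y^{1/2}$. This gives

$$Y^{1/2}\lesssim M^{k/2}+MV+M^{\beta/2}V^{1/2}\Big(\frac WY\Big)^{1/2}+M^{1/2}\Big(\frac WY\Big)^{1/2}Y^{1/4}.$$

By Young's inequality, $Y^{1/2}\lesssim M^{k+\beta}(V+W/Y)$. The first claim follows from Lemmas 2.4 and 3.4. For the second, observe that $\|\nabla u\|_4^4\le W=(W/Y)\,Y\le S^3$. ∎

## 4. Bounds for the density

Let $\Delta^{-1}$ act on functions of mean zero, and set

$$
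\begin{gathered}
\Phi(\rho)=2\mu\log\rho+\frac{\rho^\beta}\beta,\qquad \psi=\Delta^{-1}\operatorname{div}(\rho u),\\
G=u_i\,\Delta^{-1}\partial_i\partial_j(\rho u_j)-\Delta^{-1}\partial_i\partial_j(\rho u_iu_j).
\end{gathered}
$$

The continuity equation gives

$$D_t\Phi(\rho)=-\nu\xi=-F-P.\tag{4.1}$$

Taking the divergence of the momentum equation gives $F-\bar F=\dot\psi-G$. Hence

$$D_t\big(\Phi(\rho)+\psi\big)+P=G-\bar F.\tag{4.2}$$

This identity, due to Vaigant and Kazhikhov, takes the place of the one-dimensional representation of the specific volume.

**Lemma 4.1.** *We have*

$$\max_{[0,T]}\|\psi\|_\infty\lesssim M^{1+\varepsilon},\qquad \int_0^T\|G\|_\infty\,dt\lesssim M^{1+\beta/4+\varepsilon}.$$

*Proof.* The Green function $\Gamma$ of the torus satisfies $|\nabla^j\Gamma(x)|\lesssim|x|^{-j}$ for $j=1,2$. Splitting the convolution that defines $\psi$ at a radius $r<1/2$, we get

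$$\|\psi\|_\infty\lesssim r^{1/2}\|\rho u\|_4+|\log r|^{1/2}\|\rho u\|.$$

By Lemma 2.3, $\|\rho u\|\lesssim M^{1/2}$ and $\|\rho u\|_4\lesssim M(1+D)^{1/2}\lesssim Y$. Taking $r=Y^{-2}$ and using (3.14) proves the first bound.

The local parts of the two singular integrals in $G$ cancel, so

$$G(x)=\int\partial_i\partial_j\Gamma(x-y)\,\big(u_i(x)-u_i(y)\big)\,(\rho u_j)(y)\,dy.$$

Fix $\eta\in(0,1/2)$ with $3\eta k_1/2\le\varepsilon$. By Morrey's inequality, interpolation and (3.17),

$$\frac{|u(x)-u(y)|}{|x-y|^\eta}\lesssim\|\nabla u\|_{2/(1-\eta)}\le\|\nabla u\|^{1-2\eta}\|\nabla u\|_4^{2\eta}\lesssim V^{1/2-\eta}S^{3\eta/2}.$$

We split the remaining integral at the radius $r=V^{-1/2}$. Hölder's inequality and (2.12) with $q=4/\eta$ give

$$\int|x-y|^{\eta-2}|\rho u|(y)\,dy\lesssim r^{\eta/2}\|\rho u\|_{4/\eta}+r^{\eta-1}\|\rho u\|\lesssim M^{1+\beta/4}V^{(1-\eta)/2}.$$

Therefore

$$\|G\|_\infty\lesssim M^{1+\beta/4}\,V^{1-3\eta/2}S^{3\eta/2}.$$

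The second bound follows from Hölder's inequality in time, Lemma 2.4 and (3.17). ∎

**Lemma 4.2.** *We have $C^{-1}\le\rho\le C$ on $[0,T]\times\mathbb T^2$. Moreover,*

$$\max_{[0,T]}\big(Y+V+\|F\|_{H^1}+\|\omega\|_{H^1}\big)+\int_0^TW\,dt\lesssim1.\tag{4.3}$$

*Proof.* Integrate (4.2) along a particle path. Since $P\ge0$, Lemmas 2.4 and 4.1 give $\Phi(\rho)\le CM^{1+\beta/4+\varepsilon}$. Where $\rho\ge1$ we have $\Phi(\rho)\ge\rho^\beta/\beta$. Thus

$$M^\beta\lesssim M^{1+\beta/4+\varepsilon}.$$

By (2.6), $M\lesssim1$. Now (4.3) follows from (3.14), (3.4) and (3.2).

By (3.6) and (4.3), $\|P\|_\infty^2\le\Xi\lesssim1+X$. Hence $\int_0^T\|P\|_\infty dt\lesssim1$. Integrating (4.2) once more gives $\Phi(\rho)\ge-C$, which is the lower bound for $\rho$. ∎

## 5. Bounds for the absolute temperature

**Lemma 5.1.** *We have $C^{-1}\le\theta\le C$ and $|u|\le C$ on $[0,T]\times\mathbb T^2$.*

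*Proof.* By (4.3) and (3.1), the functions $F$, $\omega$ and $P$ are bounded in $L^\infty(0,T;L^8)$. So is $\nabla u$, by the div–curl estimate. Hence $u$ is bounded, and $Q+P|\xi|$ is bounded in $L^4(\Omega_T)$, where $\Omega_T=(0,T)\times\mathbb T^2$.

For $l\ge\max\theta_0$, put $w=(\theta-l)_+$, and let $A(l)$ be the measure of $\{\theta>l\}\subset\Omega_T$. Take $f(z)=(z-l)_+$ in (2.9). Since $\rho$ and $\kappa$ are bounded below,

$$\sup_{[0,T]}\|w\|^2+\int_0^T\|\nabla w\|^2dt\lesssim\iint_{\Omega_T}(Q+P|\xi|)w\lesssim\|w\|_{L^4(\Omega_T)}A(l)^{1/2}.$$

By (2.1), the left side controls $\|w\|_{L^4(\Omega_T)}^2$. Therefore

$$(l'-l)^4A(l')\le CA(l)^2\qquad\text{for }l'>l\ge\max\theta_0.$$

Take $l_j=\max\theta_0+\ell(1-2^{-j})$. If $\ell$ is large in terms of $C$ and $T^*$, induction gives $A(l_j)\le16^{-j}T^*$. Hence $\theta\le\max\theta_0+\ell$.

The pressure is now bounded. By (2.7) and (2.8),

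$$c\dot\theta-\Delta K\ge-CP^2/\nu\ge-Cc\,\theta.$$

Since $\theta\in L^2_tH^4\cap H^1_tH^2$, the function $\theta_{\min}(t)=\min_x\theta(t,x)$ is absolutely continuous. For almost every $t$, its derivative equals $\theta_t$ at a minimum point. At such a point $\nabla\theta=0$ and $\Delta K\ge0$. Thus $\theta_{\min}'\ge-C\theta_{\min}$, which gives the lower bound. ∎

## 6. The proof of the main results

It remains to bound the higher derivatives. Put

$$h(t)=1+\|\dot u\|_{H^1}+\|K\|_{H^2}.$$

By (3.3), (3.4) and Lemma 4.2, we have $h^2\lesssim1+W$. Hence $\int_0^Th^2dt\lesssim1$.

**Lemma 6.1.** *We have $\|\rho\|_{H^2}\lesssim1$ and $\|u\|_{H^2}+\|\theta\|_{H^2}\lesssim h$.*

*Proof.* By Lemma 5.1, $\theta$ is a smooth function of $K$ on a fixed compact interval. So

$$\|\theta\|_{H^2}\lesssim\|K\|_{H^2}+\|\nabla K\|_4^2\lesssim h.$$

Elliptic estimates for (2.7) give $\|\nabla F\|_4+\|\nabla\omega\|_4\lesssim\|\rho\dot u\|_4\lesssim h$. Since $\xi=(F+P)/\nu$, it follows that

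$$\|\xi\|_\infty+\|\omega\|_\infty\lesssim h,\qquad \|\nabla^2u\|_4\lesssim\|\nabla\xi\|_4+\|\nabla\omega\|_4\lesssim h\,(1+\|\nabla\rho\|_4).$$

Let $y=3+\|\nabla\Phi(\rho)\|_4$, so that $y\sim1+\|\nabla\rho\|_4$. Differentiating (4.1) in space and using (2.4), we obtain

$$y'\lesssim\|\nabla u\|_\infty\,y+\|\nabla F\|_4+\|\nabla P\|_4\lesssim h^2y\log y.$$

Hence $\|\nabla\rho\|_4\lesssim1$, and then $\|\nabla^2u\|_4+\|\nabla u\|_\infty\lesssim h$.

From $\Delta F=\operatorname{div}(\rho\dot u)$ we now get $\|\nabla^2F\|\lesssim h$. Also $\|\nabla^2P\|\lesssim\|\nabla^2\Phi(\rho)\|+h$. Differentiating (4.1) twice therefore gives

$$
\begin{aligned}
\frac d{dt}\|\nabla^2\Phi\|&\lesssim\|\nabla u\|_\infty\|\nabla^2\Phi\|+\|\nabla^2u\|_4\|\nabla\Phi\|_4+\|\nabla^2F\|+\|\nabla^2P\|\\
&\lesssim h\,\big(1+\|\nabla^2\Phi\|\big).
\end{aligned}
$$

Gronwall's inequality bounds $\|\nabla^2\Phi\|$, and hence $\|\rho\|_{H^2}$. ∎

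*Proof of Theorems 1.1 and 1.2.* By Lemmas 4.2 and 5.1, $U=(\rho,u,\theta)$ takes values in a fixed compact subset of $(0,\infty)\times\mathbb R^2\times(0,\infty)$. Write (1.1) as

$$
\begin{aligned}
\rho_t+u\cdot\nabla\rho&=-\rho\operatorname{div}u,\\
u_t-\operatorname{div}\Big(\frac{\mu\nabla u+(\mu+\lambda)(\operatorname{div}u)\,\mathrm{Id}}\rho\Big)&=\mathcal N_1,\\
\theta_t-\operatorname{div}\Big(\frac\kappa c\nabla\theta\Big)&=\mathcal N_2.
\end{aligned}
$$

Each $\mathcal N_i$ is a sum of terms $f(U)\,\partial U$ and $f(U)\,\partial U\,\partial U$ with $f$ smooth. Let $E_s=3+\|U\|_{H^s}^2$. For multi-indices $|\alpha|\le s$, Moser's product and commutator inequalities give

$$\|\mathcal N_i\|_{H^{s-1}}+\big\|[\partial^\alpha,f(U)]\nabla U\big\|\lesssim\big(1+\|\nabla U\|_\infty\big)E_s^{1/2}.$$

Apply $\partial^\alpha$ to the system and test with $\partial^\alpha U$, using the usual mollification in the transport equation. When $\alpha\ne0$, integrate by parts once in the terms containing $\mathcal N_i$. The two diffusion operators are uniformly coercive, so

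$$E_s'+C^{-1}\|\nabla(u,\theta)\|_{H^s}^2\le C\big(1+\|\nabla U\|_\infty\big)E_s^{1/2}\Big(E_s^{1/2}+\|\nabla(u,\theta)\|_{H^s}\Big).$$

By Young's inequality, (2.2), Lemma 6.1 and $s\ge3$,

$$E_s'\lesssim\big(1+\|\nabla U\|_\infty^2\big)E_s\lesssim h^2E_s\log E_s.$$

Since $\int_0^Th^2dt\lesssim1$, we conclude that $E_s\lesssim1$ on $[0,T]$.

This bound and the positive lower bounds for $\rho$ and $\theta$ are independent of $T<T^*$. Lemma 2.1, applied at a time close to $T^*$, therefore extends the solution beyond $T^*$. This contradicts the definition of $T^*$, so $T^*=\infty$.

Uniqueness follows from Lemma 2.1. If the data are $C^\infty$, the result applies for every $s$, and the equations then give smoothness in time. ∎
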